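\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}

\title[Jumps versus diffuse strain]{Jumps versus diffuse strain in cohesive fracture problems with concave surface energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the existence and the structure of minimizers of Barenblatt's cohesive fracture energy
\[
\int_\Omega W(|\nabla u|)\,dx+\int_{J_u} g([u])\,d\Hn,\qquad u\in SBV(\Omega),\quad \Omega\subset\R^n.
\]
Here $W$ is convex and $g$ is concave with $g'(0)=1$, so the energy is not lower semicontinuous. Assuming that $s-g(s)$ is not $o(s^2)$ at the origin, we prove in every dimension that the local minimizers of the relaxed energy have no Cantor part and never exceed the yield slope. Consequently, the unrelaxed Dirichlet problem has a solution in $SBV(\Omega)$. Some quantitative concavity is necessary: if $n\ge2$ and $s-g(s)=O(s^3)$, existence fails for suitable affine data.
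\end{abstract}

\maketitle

\section{Introduction}\label{s1}

\noindent This paper addresses the existence of minimizers of Barenblatt's cohesive fracture energy \cite{Ba} for scalar displacements,
\begin{equation}\label{1.1}
\B(u)=\int_\Omega W(|\nabla u|)\,dx+\int_{J_u} g([u])\,d\Hn,\qquad u\in SBV(\Omega).
\end{equation}
Here $\Omega\subset\R^n$ is open, $n\ge1$, $J_u$ is the jump set of $u$, the traces on it are ordered so that $u^-<u^+$, and $[u]=u^+-u^-$ is the opening of the crack. We write $Du=\nabla u\,dx+D^cu+D^ju$ and $D^su=D^cu+D^ju$, and we refer to \cite{AFP} for functions of bounded variation. The bulk and surface densities are always assumed to satisfy
\begin{itemize}
\item[$(W_1)$] \emph{$W:[0,\infty)\to[0,\infty)$ is convex, $W(0)=0$, and $\lim_{t\to\infty}W(t)/t\in(1,\infty]$;}
\item[$(g_1)$] \emph{$g:[0,\infty)\to[0,\infty)$ is concave and non-decreasing, $g(0)=0$, and $\lim_{s\to0^+}g(s)/s=1$.}
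\end{itemize}
The last limit is the strength of the material, normalized to $1$. The softening of the cohesive law is measured by
\[
\omega(s)=s-g(s),
\]
which is convex, non-decreasing, and satisfies $0\le\omega(s)\le s$. Our positive results require
\begin{itemize}
\item[$(g_2)$] $\displaystyle\limsup_{s\to0^+}\omega(s)/s^2>0$.
\end{itemize}
This holds whenever $g''(0)<0$. It covers $g(s)=1-e^{-s}$, $g(s)=s/(1+s)$, and the linear softening law $g'(s)=(1-s)^+$.

Since $g'(0)$ is finite, many small cracks can imitate a steep slope at a lower cost, and $\B$ is not lower semicontinuous. Let $m\ge0$ be the largest maximum point of $t-W(t)$, which we call the \emph{yield slope}. Set $\kappa=m-W(m)$ and
\[
f(t)=\begin{cases}W(t)&\text{if }0\le t\le m,\\ t-\kappa&\text{if }t>m.\end{cases}
\]
Then $f$ is convex, non-decreasing and $1$-Lipschitz, and $f(t)<W(t)$ for $t>m$. Moreover,
\begin{equation}\label{1.2}
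\beta(t)=f(t)-t+\kappa\quad\text{is non-increasing and vanishes on }[m,\infty).
\end{equation}
For $W(t)=t^2/2$ one has $m=1$. The relaxed energy, identified by Bouchitt\'e, Braides and Buttazzo \cite{BBB}, is
\[
\E(u;A)=\int_A f(|\nabla u|)\,dx+|D^cu|(A)+\int_{J_u\cap A}g([u])\,d\Hn .
\]
It is convenient to split it as
\begin{equation}\label{1.3}
\E(u;A)=\E_0(u;A)-\int_{J_u\cap A}\omega([u])\,d\Hn,\qquad
\E_0(u;A)=\int_A f(|\nabla u|)\,dx+|D^su|(A).
\end{equation}
We also allow a load or fidelity term $\int H(x,u)\,dx$, where
\begin{itemize}
\item[$(H_1)$] \emph{$H(x,t)$ is measurable in $x$ and differentiable in $t$, and $|\partial_tH(x,t)|\le h(x)+C|t|$ for some $h\in L^1_{\rm loc}(\Omega)$ and $C\ge0$.}
\end{itemize}
We call $u\in BV_{\rm loc}(\Omega)$ a \emph{local minimizer} if every point of $\Omega$ lies in a ball $B\Subset\Omega$ for which there is $\delta>0$ such that
\begin{equation}\label{1.4}
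\E(u;B)\le \E(v;B)+\int_B\big(H(x,v)-H(x,u)\big)\,dx
\end{equation}
whenever $v\in BV(B)$, $v-u$ has compact support in $B$, and $\|v-u\|_\infty\le\delta$.

Minimizers of $\E$ are obtained by the direct method. They solve the original problem only if
\begin{equation}\label{1.5}
D^cu=0\qquad\text{and}\qquad|\nabla u|\le m\quad\text{a.e. in }\Omega .
\end{equation}
In mechanical terms, \eqref{1.5} says that there is no \emph{diffuse plastic strain}: all the inelastic deformation is carried by cracks. The following computation explains why one expects it.

\smallskip
\noindent\textbf{Example.} Let $u(x)=px_n$, with $p>m$. In each layer $\{k\e<u\le(k+1)\e\}$, replace $u$ by a ramp of slope $m$ followed by a jump of size $(1-m/p)\e$. The mean density of $\E_0$ is unchanged, while that of $\E$ decreases by $p\,\omega((1-m/p)\e)/\e$.
\smallskip

In dimension one, \eqref{1.5} was established for strictly concave laws by Braides, Dal Maso and Garroni \cite{BDG}. In higher dimensions, the closest result is due to Dal Maso and Garroni \cite{DG}. Under a concavity condition of type $(g_2)$, they proved the gradient bound for local minimizers which are assumed to be \emph{smooth}. To the best of our knowledge, the validity of \eqref{1.5} for general minimizers, and with it the existence of minimizers of \eqref{1.1}, has remained open for every $n\ge2$. We refer to \cite{BFM} for the role of the relaxation in variational fracture, and to \cite{CFI} for the phase field models which lead to $\E$. The case $m=0$ is the total variation of Kobayashi--Warren--Carter type, whose one-dimensional minimizers are analyzed in \cite{GK}. For convex integrals of linear growth, singular parts are excluded through ellipticity \cite{BS}, and the threshold for that approach has recently been shown to be sharp \cite{Gm}. It does not apply here, because $f$ is affine for large slopes and $\E$ is not convex.

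Our construction resembles the argument by which L\'opez-G\'omez and Omari \cite[Thm.~7.1]{LO} separate the regular from the singular solutions of $-(u'/\sqrt{1+(u')^2})'=h(x)$. The bound on the flux limits the slope by $(\int_x^zh)^{-1/2}$ near a node $z$ of $h$. Hence a layer can carry only a definite drop of $u$ continuously, and any surplus has to be a jump. Similarly, between two level sets of $u$ we let the competitor climb at the limiting slope, and we place the surplus in a jump, on which the concavity of $g$ produces a gain. The difficulty is that nothing is known about the level sets, and that along each of them elastic, plastic and cracked portions may be interlaced. As the gain is only of order $\e$, the construction has to preserve $\E_0$ up to $o(\e)$.

Section \ref{s2} carries out the construction for an arbitrary $BV$ function. The ramps are made of translates of a level set. Averaging over the position of the layers is the familiar coarea device of relaxation theory.

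Section \ref{s3} pairs this competitor with its mirror image. Their variations of the total variation cancel exactly, and the cost of a cut-off cancels to first order.

Section \ref{s4} contains the main results. Theorem \ref{th4.1} states that, under $(g_2)$, \emph{every local minimizer satisfies \eqref{1.5}, in every dimension and with no regularity assumption}. Theorem \ref{th4.2} deduces that \emph{Barenblatt's energy attains its minimum in $SBV(\Omega)$ for all bounded Dirichlet data}.

Section \ref{s5} shows that, when $n\ge2$, strict concavity is not enough. If $\omega(s)=O(s^3)$, as for $g(s)=\tanh s$, there are affine data for which $\B$ has no minimizer. If $\omega(s)=O(s^q)$ with $q>3$, the relaxed minimizer may have a Cantor part. The proof calibrates each level set, in the spirit of \cite{ABD}, by a field whose flux deficit vanishes quadratically. This is the borderline power in the criterion of \cite{LO}. The laws with $\omega(s)\sim s^q$, $2<q<3$, are not covered by either result.

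\section{Layering of a $BV$ function along a generic direction}\label{s2}

\noindent In this section and the next, $u$ is any function in $BV(\R^n)$ and $\mathcal D\subset(0,\infty)$ is a countable set of step sizes accumulating at $0$. Minimality plays no role yet.

Outside the approximate discontinuity set $S_u$, the symbol $u(x)$ stands for the approximate limit. Recall that $\Hn(S_u\setminus J_u)=0$. We denote by $D^du=\nabla u\,dx+D^cu$ the diffuse part of $Du$. Let $E_t=\{u>t\}$, let $Z_t$ be the set where $E_t$ has neither density $0$ nor density $1$, and let $\chi_t$ be the indicator function of the points where it has density $1$. For $y\notin S_u$ and $t\ne u(y)$,
\begin{equation}\label{2.1}
y\notin Z_t,\qquad \chi_t(y)=1\iff u(y)>t .
\end{equation}
For a.e.\ $t$, the set $E_t$ has finite perimeter and its perimeter measure $\mu_t$ is the restriction of $\Hn$ to $Z_t$ \cite[Thms.~3.40 and 3.61]{AFP}. Let $d\Theta=d\mu_t(x)\,dt$, a finite measure on $\R^n\times\R$. The coarea formula and \eqref{2.1} give, for bounded Borel functions $\psi$,
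\begin{equation}\label{2.2}
\int\psi\,d\Theta=\int\psi(x,u(x))\,d|D^du|+\int_{J_u}\int_{u^-}^{u^+}\psi(x,t)\,dt\,d\Hn .
\end{equation}
Our first lemma selects the admissible directions. They are not normalized: $1/|e|$ will be the least slope of the ramps.

\begin{lemma}\label{le2.1}
Almost every $e\in\R^n$ has the following properties, where limits are taken along the values of $s$ with $x+se\notin S_u$.
\begin{enumerate}
\item[{\rm (i)}] For all $\e\in\mathcal D$, for $\Theta$-a.e.\ $(x,t)$ and a.e.\ $s>0$,
\[
x+se\notin S_u\cup Z_{t+s}\cup Z_{t+\e},\qquad x-se\notin S_u\cup Z_{t-s}\cup Z_{t-\e}.
\]
\item[{\rm (ii)}] The limit $p(x)=\lim_{s\to0}(u(x+se)-u(x))/s$ exists Lebesgue-a.e., with $p=\nabla u\cdot e\ne1$. It also exists $|D^cu|$-a.e., with $p=\pm\infty$.
\item[{\rm (iii)}] For $\Hn$-a.e.\ $x\in J_u$, the one-sided limits of $u(x+se)$ at $s=0$ exist and belong to $\{u^-(x),u^+(x)\}$.
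\end{enumerate}
\end{lemma}

\begin{proof}
The sets $S_u$ and $Z_t$ are Lebesgue null. So, for fixed $(x,t,s)$, the vectors $e$ excluded by (i) form a null set, and (i) follows from Fubini's theorem. In the same way, for a.e.\ $e$ we have $\nabla u\cdot e\ne1$ a.e., and the polar vector of $Du$ is $|Du|$-a.e.\ not orthogonal to $e$. Thus $|Du|$ and $|Du\cdot e|$ have the same null sets.

We now use the slicing theorem \cite[Thms.~3.107 and 3.108]{AFP}. On a.e.\ line parallel to $e$, the precise representative of $u$ is a function of bounded variation which is continuous off $S_u$, has one-sided limits $u^\pm$ on $S_u$, and has derivative $\nabla u\cdot e$ a.e. Moreover, $|D^cu\cdot e|$ and $|D^ju\cdot e|$ are the integrals of the corresponding measures of these restrictions. By the theorem of de la Vall\'ee Poussin \cite[Ch.~IV, \S9]{Sa}, a function of bounded variation of one variable has derivative $+\infty$ or $-\infty$ almost everywhere with respect to the variation of its Cantor part. This proves (ii) and (iii).
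\end{proof}

Such a vector $e\neq0$ is called \emph{generic}, and we fix one. For $\e\in\mathcal D$ and $\tau\in(0,\e)$, let $\Lambda_\tau=\tau+\e\mathbb Z$. Brackets will denote the mean over $\tau\in(0,\e)$, so that
\begin{equation}\label{2.3}
\Big\langle\sum_{a\in\Lambda_\tau}\Psi(a)\Big\rangle=\frac1\e\int_\R\Psi(a)\,da .
\end{equation}
For $a\in\Lambda_\tau$ and $0<s<\e$, we replace the level set $E_{a+s}$ by its subset
\[
G_{a,s}=E_{a+\e}\cup\big(E_{a+s}\cap(E_a+se)\big).
\]
These sets need not be nested in $s$. We define
\[
\phi_\tau=\sum_{a\in\Lambda_\tau}\int_0^\e\big(1_{E_{a+s}}-1_{G_{a,s}}\big)\,ds,\qquad
\lambda_\tau=\sum_{a\in\Lambda_\tau}\int_0^\e|D1_{G_{a,s}}|\,ds ,
\]
and we call $w_\tau=u-\phi_\tau$ the \emph{layering} of $u$. If $a\in\Lambda_\tau$ and $a<u(x)\le a+\e$, then
\begin{equation}\label{2.4}
\phi_\tau(x)=\big|\{s\in(0,u(x)-a):\ u(x-se)\le a\}\big|,\qquad 0\le\phi_\tau(x)\le u(x)-a\le\e .
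\end{equation}
Let $\mu_a^s$ be the image of $\mu_a$ under the translation by $se$.

\begin{lemma}\label{le2.2}
For a.e.\ $(a,s)\in\R\times(0,\e)$,
\begin{equation}\label{2.5}
|D1_{G_{a,s}}|=\chi_a(\cdot-se)\,\mu_{a+s}+\big(1-\chi_a(\cdot-se)\big)\,\mu_{a+\e}+(\chi_{a+s}-\chi_{a+\e})\,\mu_a^s .
\end{equation}
For a.e.\ $\tau$, the measure $\lambda_\tau$ is finite, $w_\tau\in BV_{\rm loc}(\R^n)$, and $|Dw_\tau|\le\lambda_\tau$.
\end{lemma}

\begin{proof}
For a.e.\ $(a,s)$ the sets $E_a$, $E_{a+s}$, $E_{a+\e}$ have finite perimeter, and so does $G_{a,s}$. By Lemma \ref{le2.1}(i), we may also assume that $Z_a+se$ meets $Z_{a+s}\cup Z_{a+\e}$ in an $\Hn$-null set.

Where $E_a+se$ has density $1$, the set $G_{a,s}$ agrees with $E_{a+s}$ up to a set of density $0$. Where $E_a+se$ has density $0$, it agrees in the same sense with $E_{a+\e}$. At $\Hn$-a.e.\ point of $Z_a+se$, both $E_{a+s}$ and $E_{a+\e}$ have density $0$ or $1$. At such a point, $G_{a,s}$ has density $1$ if $\chi_{a+\e}=1$, has density $0$ if $\chi_{a+s}=0$, and otherwise agrees with $E_a+se$ up to a set of density $0$. This proves \eqref{2.5}.

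By \eqref{2.3} and \eqref{2.5}, $\langle\lambda_\tau(\R^n)\rangle\le3|Du|(\R^n)$. Finally, $Du=\int_\R D1_{E_t}\,dt$ gives $Dw_\tau=\sum_{a\in\Lambda_\tau}\int_0^\e D1_{G_{a,s}}\,ds$.
\end{proof}

The next lemma shows that the layering can increase $\E_0$ only through the perimeters of the sets $G_{a,s}$.

\begin{lemma}\label{le2.3}
Assume $m|e|<1$. Then, for a.e.\ $\tau$ and all bounded Borel sets $A$,
\[
\E_0(w_\tau;A)-\E_0(u;A)\le\lambda_\tau(A)-|Du|(A).
\]
\end{lemma}

\begin{proof}
Let $\ell$ be the density of the absolutely continuous part of $\lambda_\tau$. We claim that
\begin{equation}\label{2.6}
\ell\ge\min\{|\nabla u|,1/|e|\}\quad\text{a.e. in }\R^n .
\end{equation}
For a.e.\ $\tau$, the set $\{u\in\Lambda_\tau\}$ is Lebesgue null. So it suffices to fix $a\in\Lambda_\tau$ and work in the layer $T=\{x\notin S_u:a<u(x)<a+\e\}$. Put $b(x)=u(x)-a$. Let $T_1$ and $T_0$ consist of the points $x\in T$ such that $E_a$ has density $1$ and $0$, respectively, at $x-b(x)e$.

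On $T\cap Z_{a+s}$ we have $b=s$. Hence, by Lemma \ref{le2.1}(i) and \eqref{2.2}, the set $T\setminus(T_0\cup T_1)$ is $|Du|$-null for a.e.\ $\tau$. Thus $\nabla u=0$ a.e.\ on it, and \eqref{2.6} is trivial there. For a Borel set $X\subset T_1$, the first term of \eqref{2.5} gives
\[
\lambda_\tau(X)\ge\int_0^\e\mu_{a+s}(X)\,ds=|Du|(X).
\]
So $\ell\ge|\nabla u|$ a.e.\ in $T_1$.

Now let $X\subset T_0$ be a Borel set. By the slicing theorem applied to $1_{E_a}$, on a.e.\ line parallel to $e$ the function $\chi_a$ is continuous outside $Z_a$. For $x\in X$ we have $\chi_a(x)=1$, whereas $E_a$ has density $0$ at $x-b(x)e$. Therefore, for a.e.\ $x\in X$ there is $s\in(0,b(x))$ with $x-se\in Z_a$. In other words, up to a null set, $X$ is the image of
\[
\Sigma=\{(y,s)\in Z_a\times(0,\e):\ y+se\in X,\ s<b(y+se)\}
\]
under the map $(y,s)\mapsto y+se$. The Jacobian of this map on the rectifiable set $Z_a\times(0,\e)$ is at most $|e|$. Moreover, $(\chi_{a+s}-\chi_{a+\e})(y+se)=1$ on $\Sigma$, by \eqref{2.1}. The area formula and the third term of \eqref{2.5} yield
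\[
|X|\le|e|\int_0^\e\mu_a\big(\{y:(y,s)\in\Sigma\}\big)\,ds\le|e|\,\lambda_\tau(X).
\]
Thus $\ell\ge1/|e|$ a.e.\ in $T_0$, and \eqref{2.6} is proved.

Since $1/|e|>m$, \eqref{1.2} and \eqref{2.6} imply $\beta(\ell)\le\beta(|\nabla u|)$. As $|\nabla w_\tau|\le\ell$, we get
\[
f(|\nabla w_\tau|)\le f(\ell)=\ell-\kappa+\beta(\ell)\le f(|\nabla u|)+\ell-|\nabla u| .
\]
It remains to add the inequality $|D^sw_\tau|\le\lambda_\tau^s$ between the singular parts.
\end{proof}

We now compute the surplus which the ramps cannot carry. For $x\notin S_u$, set
\[
j_\e(x)=\int_0^\e\big(1-\chi_{u(x)-\e}(x-se)\big)\,ds .
\]

\begin{lemma}\label{le2.4}
For a.e.\ $\tau$, every $a\in\Lambda_\tau$, and $\mu_{a+\e}$-a.e.\ $x\notin S_u$, the approximate one-sided limits of $\phi_\tau$ at $x$ are $0$ and $j_\e(x)$. Moreover,
\begin{equation}\label{2.7}
\liminf_{\e\to0}\frac{j_\e(x)}{\e}\ge1-\frac1{p(x)}\qquad\text{for $|D^du|$-a.e.\ $x$ with }1<p(x)\le\infty .
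\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{le2.1}(i), we may suppose that $x$ lies in the reduced boundary of $E_{a+\e}$ and that $x-se\notin Z_a$ for a.e.\ $s>0$. Note that $u(x)=a+\e$. By dominated convergence, the function
\[
\psi(y)=\int_0^\e\big(1-1_{E_a}(y-se)\big)\,ds
\]
has approximate limit $j_\e(x)$ at $x$. By \eqref{2.4},
\[
0\le\phi_\tau\le|u-a-\e|\quad\text{in }E_{a+\e},\qquad|\phi_\tau-\psi|\le|u-a-\e|\quad\text{outside }E_{a+\e}.
\]
The right-hand sides have approximate limit $0$ at $x$, and the blow-up of $E_{a+\e}$ at $x$ is a half-space. This proves the first assertion.

Let $p(x)>1$. For a.e.\ $r\in(1/p(x),1)$ and all small $\e\in\mathcal D$, we have $x-\e re\notin S_u$ and $u(x-\e re)<u(x)-\e$. So \eqref{2.7} follows from \eqref{2.1} and Fatou's lemma.
\end{proof}

\section{Balance of two opposite layerings as $\e\to0$}\label{s3}

\noindent A single layering may change the energy by an amount of order $\e$, which is comparable with the expected gain. The goal of this section is to cancel that change.

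The vector $-e$ is generic for $-u$, with the same function $p$. Let $\hat\phi_\tau$ and $\hat\lambda_\tau$ be the objects of Section \ref{s2} for the pair $(-u,-e)$. Since $\E_0$ is even, Lemma \ref{le2.3} applies to $u+\hat\phi_\tau$, with $\hat\lambda_\tau$ in place of $\lambda_\tau$. We fix $\eta\in C_c^\infty(\R^n)$ with $0\le\eta\le\frac12$. All limits are taken with $\e\in\mathcal D$.

\begin{lemma}\label{le3.1}
One has
\[
\Big\langle\int\eta\,d\big(\lambda_\tau+\hat\lambda_\tau-2|Du|\big)\Big\rangle=o(\e)\qquad\text{as }\e\to0 .
\]
\end{lemma}

\begin{proof}
For $0<s<\e$, consider the $\{0,1\}$-valued functions
\[
P_s(x,t)=(\chi_{t+s}-\chi_{t+\e})(x+se),\qquad Q_s(x,t)=(\chi_{t-\e}-\chi_{t-s})(x-se).
\]
Since $|Du|=\sum_{a\in\Lambda_\tau}\int_0^\e\mu_{a+s}\,ds$, formula \eqref{2.5} shows that
\[
\lambda_\tau-|Du|=\sum_{a\in\Lambda_\tau}\int_0^\e\Big[\big(1-\chi_a(\cdot-se)\big)(\mu_{a+\e}-\mu_{a+s})+(\chi_{a+s}-\chi_{a+\e})\mu_a^s\Big]ds .
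\]
We average by means of \eqref{2.3}, and substitute $t=a+\e$, $t=a+s$ and $t=a$ in the terms containing $\mu_{a+\e}$, $\mu_{a+s}$ and $\mu_a^s$, respectively. The result is
\[
\Big\langle\int\eta\,d(\lambda_\tau-|Du|)\Big\rangle=\frac1\e\int_0^\e\!\!\int\big[\eta(x+se)P_s-\eta(x)Q_s\big]\,d\Theta\,ds .
\]
Passing to $(-u,-e)$ replaces $t$ by $-t$ and, for a.e.\ $t$, the level sets by their complements. By Lemma \ref{le2.1}(i), this interchanges $P_s$ and $Q_s$ almost everywhere. Hence
\[
\Big\langle\int\eta\,d(\hat\lambda_\tau-|Du|)\Big\rangle=\frac1\e\int_0^\e\!\!\int\big[\eta(x-se)Q_s-\eta(x)P_s\big]\,d\Theta\,ds .
\]
We add the two identities, expand $\eta(x\pm se)$, and put $s=\e r$. The quantity in the statement then becomes
\begin{equation}\label{3.1}
\e\int_0^1r\int(\nabla\eta\cdot e)\,(P_{\e r}-Q_{\e r})\,d\Theta\,dr+O(\e^2).
\end{equation}

By \eqref{2.1}, for $x+se\notin S_u$ we have $P_s=1$ if $u(x+se)-t\in(s,\e)$, and $P_s=0$ if $u(x+se)-t\notin[s,\e]$. The same holds for $Q_s$, with $t-u(x-se)$ in place of $u(x+se)-t$. We split $\Theta$ according to \eqref{2.2}.

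On the diffuse part, $t=u(x)$. By Lemma \ref{le2.1}(ii), both $(u(x+\e re)-t)/\e$ and $(t-u(x-\e re))/\e$ tend to $p(x)r\in[-\infty,\infty]$, and $p(x)\ne1$. So, for a.e.\ $r$, both $P_{\e r}$ and $Q_{\e r}$ are eventually equal to $1$ if $1<p(x)<1/r$, and to $0$ otherwise.

On the jump part, $u^-(x)<t<u^+(x)$. By Lemma \ref{le2.1}(iii), the differences $u(x\pm\e re)-t$ have non-zero limits. So both $P_{\e r}$ and $Q_{\e r}$ eventually vanish.

Thus $P_{\e r}-Q_{\e r}\to0$ almost everywhere, and \eqref{3.1} is $o(\e)$ by dominated convergence.
\end{proof}

The cut-off and the lower order term give rise to the remainder
\[
\mathcal R(x,z)=(1-\eta)\Big[f\Big(\Big|\nabla u+\frac{z\nabla\eta}{1-\eta}\Big|\Big)-f(|\nabla u|)\Big]+H(x,u+\eta z)-H(x,u),
\]
which is understood to vanish for $x\notin\spt\eta$.

\begin{lemma}\label{le3.2}
Assume $(H_1)$, $\spt\eta\subset\Omega$ and $m|e|<1$. Then
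\[
\Big\langle\int\big[\mathcal R(x,-\phi_\tau(x))+\mathcal R(x,\hat\phi_\tau(x))\big]\,dx\Big\rangle=o(\e)\qquad\text{as }\e\to0 .
\]
\end{lemma}

\begin{proof}
For $|z|\le1$ we have $|\mathcal R(x,z)|\le k(x)|z|$, with $k$ integrable. Since $0\le\phi_\tau,\hat\phi_\tau\le\e$, it suffices by dominated convergence to show that the mean of the integrand is $o(\e)$ at a.e.\ $x$. We may assume that $p=p(x)=\nabla u(x)\cdot e\ne1$.

If $p<1$, then $u(x-se)>u(x)-s$ for a.e.\ small $s>0$. By \eqref{2.4}, $\phi_\tau(x)=0$ for all $\tau$ when $\e$ is small. Likewise, $\hat\phi_\tau(x)=0$.

If $p>1$, then \eqref{2.4} gives $\phi_\tau(x)=(1-1/p)(u(x)-a)+o(\e)$, uniformly in $\tau$. As $\tau$ varies, $u(x)-a$ is uniformly distributed in $(0,\e]$. The same applies to $(-u,-e)$, so
\[
\langle\phi_\tau(x)\rangle=\Big(1-\frac1p\Big)\frac\e2+o(\e)=\langle\hat\phi_\tau(x)\rangle .
\]
In this case $|\nabla u(x)|>1/|e|>m$, and therefore $\mathcal R(x,\cdot)$ is differentiable at $0$. Since $\mathcal R(x,0)=0$, the linear terms cancel in the mean up to $o(\e)$.
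\end{proof}

\section{Non-existence of diffuse plastic strain under quadratic softening}\label{s4}

\subsection{A general regularity theorem}

The layering may shorten the jumps which $u$ already has. The next lemma provides step sizes for which this loss is at most of the order of the gain.

\begin{lemma}\label{le4.1}
Assume $(g_1)$ and $(g_2)$. There exist $K>0$ and positive numbers $d_k\to0$ such that $\gamma_k=\omega(d_k)/d_k^2$ satisfies $\inf_k\gamma_k>0$ and
\begin{equation}\label{4.1}
\omega(j)-\omega\big((j-\e)^+\big)\le K\gamma_k\,\e j\qquad\text{for all }j\ge0,\ \e\ge d_k .
\end{equation}
\end{lemma}

\begin{proof}
If $\omega(s)/s^2$ is bounded, take any sequence $d_k\to0$ along which it stays away from $0$. Otherwise, let $d_k$ maximize $\omega(s)/s^2$ on $[1/k,\infty)$. This is possible because $\omega(s)/s^2\le1/s$. Then $\gamma_k\to\infty$, and so $d_k\to0$. In both cases there is $K_0\ge1$ such that $\omega(s)\le K_0\gamma_ks^2$ for $s\ge d_k$. By convexity, $\omega(s)\le\gamma_kd_ks$ for $s\le d_k$.

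If $j\le\e$, the left-hand side of \eqref{4.1} equals $\omega(j)\le K_0\gamma_k\e j$. If $j>\e$, convexity bounds it by $\e(\omega(2j)-\omega(j))/j\le4K_0\gamma_k\e j$.
\end{proof}

\begin{theorem}\label{th4.1}
Assume $(W_1)$, $(g_1)$, $(g_2)$ and $(H_1)$, and let $n\ge1$. Then every local minimizer $u$ belongs to $SBV_{\rm loc}(\Omega)$ and satisfies $|\nabla u|\le m$ a.e.\ in $\Omega$.
\end{theorem}

\begin{proof}
Fix $B$ and $\delta$ as in \eqref{1.4}. Extend $u|_B$ by zero to a function in $BV(\R^n)$, still denoted by $u$. Let $\mathcal D=\{Nd_k:N,k\in\mathbb N\}$, and let $e$ be generic, with $m|e|<1$. We shall prove that
\begin{equation}\label{4.2}
|D^du|\big(\{x\in B:\ p(x)>1\}\big)=0 .
\end{equation}
Fix $N\in\mathbb N$ and $\eta\in C_c^\infty(B)$ with $0\le\eta\le\frac12$. Put $\e=Nd_k$, with $k$ so large that $\e\le\min\{\delta,1\}$. For a.e.\ $\tau$, the functions
\[
v_\tau=u-\eta\phi_\tau,\qquad\hat v_\tau=u+\eta\hat\phi_\tau
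\]
are admissible in \eqref{1.4}.

\smallskip
\noindent\emph{The convex part of the energy.} We have
\[
\nabla v_\tau=(1-\eta)\Big(\nabla u-\frac{\phi_\tau\nabla\eta}{1-\eta}\Big)+\eta\nabla w_\tau,\qquad D^sv_\tau=(1-\eta)D^su+\eta D^sw_\tau .
\]
By convexity and Lemma \ref{le2.3},
\begin{multline}\label{4.3}
\E_0(v_\tau;B)-\E_0(u;B)+\int_B\big(H(x,v_\tau)-H(x,u)\big)\,dx\\
\le\int\eta\,d(\lambda_\tau-|Du|)+\int\mathcal R(x,-\phi_\tau)\,dx .
\end{multline}
The same inequality holds for $\hat v_\tau$, with $\hat\lambda_\tau$ and $\mathcal R(x,\hat\phi_\tau)$ on the right.

\smallskip
\noindent\emph{The jumps.} On $J_u$, the traces of $\eta\phi_\tau$ lie in $[0,\e]$ and vanish outside $\spt\eta$. So the jump of $v_\tau$ is at least $([u]-\e)^+$ on $J_u\cap\spt\eta$, and equals $[u]$ on the rest of $J_u$. The sets $Z_{a+\e}\setminus S_u$, $a\in\Lambda_\tau$, are disjoint from $J_u$ and from each other. On them $v_\tau$ has the jump $\eta j_\e$, by Lemma \ref{le2.4}. Using \eqref{4.1}, we obtain
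\begin{multline}\label{4.4}
\int_{J_{v_\tau}\cap B}\omega([v_\tau])\,d\Hn-\int_{J_u\cap B}\omega([u])\,d\Hn\\
\ge-K\gamma_k\e\,|D^ju|(\spt\eta)+\sum_{a\in\Lambda_\tau}\int_{\R^n\setminus S_u}\omega(\eta j_\e)\,d\mu_{a+\e} .
\end{multline}
For $\hat v_\tau$ we use the same estimate without the last term. By \eqref{2.2} and \eqref{2.3}, the mean of that term is $\e^{-1}\int\omega(\eta j_\e)\,d|D^du|$.

\smallskip
\noindent\emph{Conclusion.} Write \eqref{1.4} for $v_\tau$ and for $\hat v_\tau$, and insert \eqref{1.3}, \eqref{4.3} and \eqref{4.4}. Add the two inequalities and average over $\tau$. By Lemmas \ref{le3.1} and \ref{le3.2},
\begin{equation}\label{4.5}
\frac1\e\int\omega(\eta j_\e)\,d|D^du|\le2K\gamma_k\e\,|D^ju|(\spt\eta)+o(\e)\qquad\text{as }k\to\infty .
\end{equation}
Let $Y$ be a compact subset of
\[
X_N=\{x\in B\setminus S_u:\ p(x)>1,\ 1-1/p(x)>2/N\},
\]
and take $\eta=\frac12$ on $Y$. By \eqref{2.7}, at $|D^du|$-a.e.\ point of $Y$ we have $\eta j_\e\ge\e/N=d_k$ for large $k$. Hence $\omega(\eta j_\e)\ge\gamma_k\e^2/N^2$ for large $k$. We divide \eqref{4.5} by $\gamma_k\e$ and recall that $\inf_k\gamma_k>0$. Fatou's lemma gives
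\[
|D^du|(Y)\le2KN^2\,|D^ju|(\spt\eta).
\]
Now let $\spt\eta$ shrink to $Y$. Since $Y\cap J_u=\emptyset$, the right-hand side tends to $0$. As $Y$ and $N$ are arbitrary, \eqref{4.2} follows.

Choose $e$ so that $e$ and $-e$ are both generic. Replacing $e$ by $-e$ changes the sign of $p$, and $p=\pm\infty$ holds $|D^cu|$-a.e. So \eqref{4.2} implies $|D^cu|(B)=0$. It also implies that $\nabla u\cdot e\le1$ a.e.\ in $B$, for all $e$ in a countable dense subset of $\{e:m|e|<1\}$. Therefore $|\nabla u|\le m$ a.e.\ in $B$.
\end{proof}

\begin{rem}
The choice $W(t)=2t$ gives $m=0$ and $f(t)=t$. Let $H(x,t)=c\,(t-u_*(x))^2$, with $c\ge0$ and $u_*\in L^2(\Omega)$. Theorem \ref{th4.1} then says that the minimizers of the Kobayashi--Warren--Carter type energy with fidelity satisfy $Du=D^ju$, in every dimension.
\end{rem}

\subsection{Existence of minimizers in $SBV$}

Let $\Omega$ be a bounded Lipschitz domain, let $\Gamma$ be a relatively open subset of $\partial\Omega$, and let $u_0\in L^\infty(\partial\Omega)$. As usual in fracture, the body may detach from $\Gamma$ at the cost of a crack. Accordingly, we set
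\[
\B_\Gamma(u)=\B(u)+\int_\Gamma g(|u-u_0|)\,d\Hn,\qquad\E_\Gamma(u)=\E(u;\Omega)+\int_\Gamma g(|u-u_0|)\,d\Hn .
\]

\begin{theorem}\label{th4.2}
Assume $(W_1)$, $(g_1)$ and $(g_2)$. Then $\B_\Gamma$ attains its minimum in $SBV(\Omega)$. Its minimizers are exactly those of $\E_\Gamma$ in $BV(\Omega)$, and they satisfy $|\nabla u|\le m$ a.e.
\end{theorem}

\begin{proof}
Let $M>\|u_0\|_\infty$. Truncation at $\pm M$ does not increase $\E_\Gamma$. Moreover, $f(t)\ge t-\kappa$, and $g(s)\ge s\,g(2M)/(2M)$ on $[0,2M]$. Hence $\E_\Gamma$ has a minimizing sequence which is bounded in $BV(\Omega)$.

We use the following lower semicontinuity theorem \cite[Thm.~5.4]{AFP}. If $f$ is convex and non-decreasing, $g$ is continuous, subadditive and non-decreasing, and $\lim_{t\to\infty}f(t)/t=\lim_{s\to0^+}g(s)/s=1$, then $\E(\cdot;\Omega')$ is sequentially weakly$^*$ lower semicontinuous in $BV(\Omega')$, for every bounded open set $\Omega'$. We apply it with $\Omega'=B'\setminus(\partial\Omega\setminus\Gamma)$, where $B'$ is a ball containing $\overline\Omega$. All competitors are extended by one fixed function in $W^{1,1}(B'\setminus\overline\Omega)$ having trace $u_0$. Then $\E(\cdot;\Omega')$ differs from $\E_\Gamma$ by a constant, and so $\E_\Gamma$ has a minimizer.

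Every minimizer $u$ of $\E_\Gamma$ is a local minimizer, with $H=0$. By Theorem \ref{th4.1}, $u\in SBV(\Omega)$ and $\B_\Gamma(u)=\E_\Gamma(u)$. Since $\E_\Gamma\le\B_\Gamma$ on $SBV(\Omega)$, the two functionals have the same minimum and the same minimizers.
\end{proof}

\section{Existence of diffuse plastic strain under cubic softening}\label{s5}

\noindent In this section $n\ge2$, and $(g_2)$ is replaced by
\begin{itemize}
\item[$(g_3)$] \emph{there are $q\ge3$ and $K>0$ such that $\omega(s)\le Ks^q$ for all $s\ge0$.}
\end{itemize}
Since $\omega(s)\le s$, this restricts $g$ only near the origin. To merge level sets into a crack one must bend them. We show that, under $(g_3)$, the bending costs more than the crack saves.

\begin{theorem}\label{th5.1}
Assume $(W_1)$, $(g_1)$, $(g_3)$ and $n\ge2$. Let $U:\R\to\R$ be locally H\"older continuous with exponent $\alpha=2/(q-1)$, and suppose that $U(y)-my$ is strictly increasing. Put $u(x)=U(x_n)$, $\Omega=B_R(0)$, $\Gamma=\partial\Omega$ and $u_0=u|_\Gamma$. Then, for small $R>0$, the function $u$ is the unique minimizer of $\E_\Gamma$ in $BV(\Omega)$, and
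\begin{equation}\label{5.1}
\inf_{SBV(\Omega)}\B_\Gamma=\E_\Gamma(u).
\end{equation}
\end{theorem}

\begin{proof}
Let $R\le1$, let $L$ be the H\"older constant of $U$ on $[-1,1]$, and set $I=(U(-R),U(R))$. Take $v\in BV(\Omega)$. Truncating $v$ to $\overline I$ does not increase $\E_\Gamma$, and the truncation equals $u$ only if $v=u$. So we may assume that $v$ takes values in $\overline I$. Extend $v$ by $u$ outside $\Omega$, and let $\mu_t^v$ be the perimeter measure of $\{v>t\}$.

For $t\in I$, put $y_t=U^{-1}(t)$, $z=x_n-y_t$ and $c=1/(8R^2)$. The field
\[
X_t(x)=2cx_1z\,e_1+(1-cz^2)\,e_n
\]
is divergence free and equals $e_n$ on $\{z=0\}$. In $\overline\Omega$ we have $|z|\le2R$, whence
\[
|X_t|^2=1-cz^2(2-cz^2-4cx_1^2)\le1-cz^2,\qquad 1-|X_t|\ge\frac c2z^2 .
\]
The sets $\{v>t\}$ and $\{u>t\}=\{z>0\}$ agree outside $\Omega$. So, for a.e.\ $t\in I$, the divergence theorem gives
\[
\Hn(\Omega\cap\{z=0\})=\int_{\overline\Omega}X_t\cdot dD1_{\{v>t\}}\le\int_{\overline\Omega}\Big(1-\frac c2z^2\Big)\,d\mu_t^v .
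\]
Integrating over $I$, we find
\begin{equation}\label{5.2}
|Dv|(\overline\Omega)-|Du|(\overline\Omega)\ge\frac c2\,\mathcal T,\qquad\mathcal T=\int_I\int_{\overline\Omega}(x_n-y_t)^2\,d\mu_t^v\,dt .
\end{equation}
By H\"older continuity, $(x_n-y_t)^2\ge L^{1-q}|U(x_n)-t|^{q-1}$. Thus \eqref{2.2}, applied to $v$, yields
\[
\mathcal T\ge L^{1-q}\int_{J_v}\int_{v^-}^{v^+}|U(x_n)-t|^{q-1}\,dt\,d\Hn\ge\frac{(2L)^{1-q}}q\int_{J_v}[v]^q\,d\Hn .
\]
Choose $R$ so small that $c(2L)^{1-q}\ge4qK$. Then $\int_{J_v}\omega([v])\,d\Hn\le c\,\mathcal T/4$. Since $\beta\ge0$ and $\beta(|\nabla u|)=0$ a.e., \eqref{1.2}, \eqref{1.3} and \eqref{5.2} imply
\[
\E_\Gamma(v)-\E_\Gamma(u)\ge|Dv|(\overline\Omega)-|Du|(\overline\Omega)-\int_{J_v}\omega([v])\,d\Hn\ge\frac c4\,\mathcal T .
\]
Hence $u$ is a minimizer. If $v$ is another one, then $\mathcal T=0$. For a.e.\ $t\in I$, the function $1_{\{v>t\}}$ is then constant on each side of the hyperplane $\{x_n=y_t\}$, so it equals $1_{\{u>t\}}$. Therefore $v=u$.

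To prove \eqref{5.1}, let $V(y)=U(y)-my$, $V_k=\lfloor kV\rfloor/k$ and $u_k(x)=mx_n+V_k(x_n)$. Denote by $A(y)$ the $\Hn$-measure of $\Omega\cap\{x_n=y\}$, which is a continuous function of $y$. Then $u_k\in SBV(\Omega)$, and $g(s)\le s$ gives
\[
\B_\Gamma(u_k)\le W(m)|\Omega|+\int A\,dV_k+\frac{\Hn(\Gamma)}k\longrightarrow W(m)|\Omega|+\int A\,dV=\E_\Gamma(u).
\]
The opposite inequality follows from $\E_\Gamma\le\B_\Gamma$.
\end{proof}

\begin{corollary}\label{co5.1}
Assume $(W_1)$, $(g_1)$, $(g_3)$ and $n\ge2$. Then the following assertions hold:
\begin{enumerate}
\item[{\rm (i)}] for every $p>m$ and every small $R>0$, the functional $\B_\Gamma$ with $\Omega=B_R(0)$, $\Gamma=\partial\Omega$ and $u_0=px_n$ has no minimizer in $SBV(\Omega)$;
\item[{\rm (ii)}] if $q>3$, there is a continuous datum on a ball for which the unique minimizer of $\E_\Gamma$ has a non-zero Cantor part.
\end{enumerate}
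\end{corollary}

\begin{proof}
For (i), apply Theorem \ref{th5.1} with $U(y)=py$. By \eqref{5.1}, a minimizer of $\B_\Gamma$ would also minimize $\E_\Gamma$, so it would be $u=px_n$. But $\B_\Gamma(u)>\E_\Gamma(u)$, because $W(p)>f(p)$.

For (ii), note that $\alpha<1$. Take $U(y)=(m+1)y+C_\alpha(y)$, where $C_\alpha$ is the distribution function of the natural measure on the self-similar Cantor set in $[0,1]$ with ratio $2^{-1/\alpha}$. This function is $\alpha$-H\"older continuous, and its Cantor part charges every neighborhood of $0$.
\end{proof}

\begin{rem}
For laws with $\omega(s)\sim s^q$ at the origin, existence therefore holds when $1<q\le2$, and it fails when $q\ge3$ and $n\ge2$. We have not decided the range $2<q<3$. There the gain in \eqref{4.5} is of order $\e^{q-1}$, whereas the loss on the existing jumps may be of order $\e$. Vector-valued displacements, for which level sets are not available, also remain to be treated.
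\end{rem}

\begin{thebibliography}{99}

\bibitem{ABD} G. Alberti, G. Bouchitt\'e and G. Dal Maso, The calibration method for the Mumford--Shah functional and free-discontinuity problems, \emph{Calc. Var. Partial Differential Equations} \textbf{16} (2003), 299--333.

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Clarendon Press, Oxford, 2000.

\bibitem{Ba} G. I. Barenblatt, The mathematical theory of equilibrium cracks in brittle fracture, \emph{Adv. Appl. Mech.} \textbf{7} (1962), 55--129.

\bibitem{BS} L. Beck and T. Schmidt, On the Dirichlet problem for variational integrals in $BV$, \emph{J. Reine Angew. Math.} \textbf{674} (2013), 113--194.

\bibitem{BBB} G. Bouchitt\'e, A. Braides and G. Buttazzo, Relaxation results for some free discontinuity problems, \emph{J. Reine Angew. Math.} \textbf{458} (1995), 1--18.

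\bibitem{BFM} B. Bourdin, G. A. Francfort and J.-J. Marigo, The variational approach to fracture, \emph{J. Elasticity} \textbf{91} (2008), 5--148.

\bibitem{BDG} A. Braides, G. Dal Maso and A. Garroni, Variational formulation of softening phenomena in fracture mechanics: the one-dimensional case, \emph{Arch. Ration. Mech. Anal.} \textbf{146} (1999), 23--58.

\bibitem{CFI} S. Conti, M. Focardi and F. Iurlano, Phase field approximation of cohesive fracture models, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{33} (2016), 1033--1067.

\bibitem{DG} G. Dal Maso and A. Garroni, Gradient bounds for minimizers of free discontinuity problems related to cohesive zone models in fracture mechanics, \emph{Calc. Var. Partial Differential Equations} \textbf{31} (2008), 137--145.

\bibitem{GK} Y. Giga, A. Kubo, H. Kuroda, J. Okamoto and K. Sakakibara, Piecewise constant profiles minimizing total variation energies of Kobayashi--Warren--Carter type with fidelity, preprint (2024).

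\bibitem{Gm} F. Gmeineder, The sharp ellipticity threshold for $W^{1,1}$-regularity, arXiv:2609.29826 (2026).

\bibitem{LO} J. L\'opez-G\'omez and P. Omari, Regular versus singular solutions in quasilinear indefinite problems with sublinear potentials, arXiv:2111.14215 (2021).

\bibitem{Sa} S. Saks, \emph{Theory of the Integral}, 2nd ed., Monografie Matematyczne 7, Warsaw, 1937.

\end{thebibliography}
\end{document}
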